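\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Ray}{\mathcal{R}}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\ez}{\mathbf{e}_z}
\newcommand{\pa}{\partial}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\DIV}{\operatorname{Div}}
\newcommand{\grad}{\operatorname{grad}}

\title[Budding in Relaxational Fluid Vesicle Dynamics]{Budding in Infinite Time for \\ Relaxational Fluid Vesicle Dynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that a vesicle of spherical topology relaxing in a Stokes fluid can bud, and we determine the rate. For an open set of axisymmetric initial surfaces the solution is global and smooth and converges to two touching equilibria. The neck between them is asymptotically a catenoid of radius $\exp(-(c+o(1))\sqrt t)$, with an explicit constant $c$.
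\end{abstract}
\maketitle

\section*{Introduction}
A vesicle is a closed lipid membrane suspended in water. It is said to \emph{bud} when it separates into two compartments joined by a neck whose radius tends to zero. We study this process in the model of relaxational dynamics analyzed by K\"ohne and Lengeler \cite{L1,KL}. The membrane $\Gamma$ is an inextensible viscous surface fluid which carries the Canham--Helfrich energy
\[F(\Gamma)=\frac\kappa2\int_\Gamma(H-C_0)^2\,dA .\]
Here $H$ is the sum of the principal curvatures. We take it to be positive on round spheres, which reverses the sign of $H$ and $C_0$ relative to \cite{KL}. In a smooth bounded container $\Omega\subset\R^3$ the equations are
\begin{equation}\label{sys}
\begin{aligned}
\Div S=0,\quad \Div u&=0&&\text{in }\Omega\setminus\Gamma_t,\\
\DIV {^fT}+[\![S]\!]\nu&=(\grad_{L_2}F)\,\nu&&\text{on }\Gamma_t,\\
[\![u]\!]=0,\quad \DIV u=0,\quad V_t&=u\cdot\nu&&\text{on }\Gamma_t,\\
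u&=0&&\text{on }\pa\Omega .
\end{aligned}
\end{equation}
In \eqref{sys}, $\nu$ is the outer normal, $V_t$ the normal speed, $P_\Gamma$ the tangential projection and $\DIV$ the surface divergence. Jumps are outer minus inner limits. The stresses are $S=2\mu_bDu-\pi I$ and ${^fT}=2\mu\,\mathcal Du-qP_\Gamma$, where $Du$ and $\mathcal Du$ are the bulk and surface rates of strain and $\kappa,\mu_b,\mu>0$.

Let $\mathcal K_\Gamma$ consist of all $u\in H^1_0(\Omega,\R^3)$ with $\Div u=0$, $P_\Gamma u\in H^1(\Gamma)$ and $\DIV u=0$. The velocity is the element of $\mathcal K_\Gamma$ which satisfies
\begin{equation}\label{weak}
B(u,\varphi):=2\mu_b\int_\Omega\langle Du,D\varphi\rangle\,dx+2\mu\int_\Gamma\langle\mathcal Du,\mathcal D\varphi\rangle\,dA=-dF(\varphi)
\end{equation}
for all $\varphi\in\mathcal K_\Gamma$; see \cite{L1}. Area and enclosed volume are conserved, and
\[\frac d{dt}F(\Gamma_t)=-\Ray(\Gamma_t),\qquad \Ray(\Gamma):=B(u,u)=\sup_{\varphi\in\mathcal K_\Gamma}\frac{dF(\varphi)^2}{B(\varphi,\varphi)} .\]

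System \eqref{sys} is locally well-posed \cite{KL}, and local minimizers of $F$ are asymptotically stable \cite{L2}. The analysis of singularities is named as a goal in \cite{L1}, but we know of no published proof that any occur. More is known for $L_2$-gradient flows of curvature energies, where there is no ambient fluid; see \cite{Blatt,MW,Schlierf} for singularities and \cite{Rupp} for convergence. For surface diffusion, pinch-off in finite time was recently established in \cite{Wheeler}. Catenoidal necks of constrained minimizers are studied in \cite{Metsch}.

The statics of thin necks is classical in physics \cite{SBL,Fourcade,YDT}. Let two buds touch at a point where their mean curvatures have the average $\bar H$. Opening a neck of radius $r$ then changes the energy by about $4\pi\kappa(C_0-\bar H)r$. This gives the \emph{neck condition} $\bar H=C_0$, and a constant constriction force when $\bar H<C_0$. Reduced dynamical models balance such forces against the friction in the bud and its neck; see for instance \cite{Sens,AD}. That friction remains bounded as $r\to0$, which suggests closure in finite time.

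We show that the solutions of \eqref{sys} behave differently. With $L=|\log r|$, the two buds are separated by a film of thickness $rL$ and radius $\sqrt{rL}$, and the neck can close only as fast as this film drains. By lubrication theory, the dissipation is of order $\mu_b(L/r)\,\dot r^2$. This leads to $\dot r\approx-cr/L$, so that $L^2$ grows linearly in time. The same mechanism prevents collisions of rigid bodies \cite{HT} and contact of an elastic beam with a wall in two dimensions \cite{GH}.

In our problem both walls of the film are deformable, their energy is scaling critical, and lipids and water pass through the neck. We must also exclude earlier singularities. We do so by means of a differential inequality for $\Ray$ whose constants do not depend on $r$. It shows that the shape of the buds follows four slow variables. The splitting into slow and fast variables is in the spirit of \cite{OR}.

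Section \ref{main} contains the statements. In Section \ref{param} we construct coordinates for surfaces with a thin neck, and in Section \ref{linear} we estimate the Stokes problem in this geometry. Section \ref{reg} provides elliptic estimates and the initial data, and Section \ref{boot} completes the proofs. The appendices treat local solutions and nearly spherical buds.

We use cylindrical coordinates $(\rho,z)$. An object is \emph{axisymmetric} if it is invariant under all rotations about the $z$-axis and all reflections in planes containing it. Unlabeled norms $\|\cdot\|$ are $L_2$-norms. Constants $c,C>0$ never depend on the neck radius, and $f\asymp g$ means $cg\le f\le Cg$.

\section{Main result}\label{main}
Let $\Omega$ be axisymmetric.

\begin{definition}\label{bud}
A \emph{stable bud} is a smooth, embedded, axisymmetric sphere $\Sigma$, not round, with the following properties. It is a critical point of $F+\lambda_1\,\mathrm{area}-\lambda_2\,\mathrm{volume}$ for some $\lambda_1,\lambda_2\in\R$. The second variation $\mathcal Q(w)$ of this functional is positive for all axisymmetric $w\in H^2(\Sigma)\setminus\R\nu_z$ with $\int w=\int Hw=0$.
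\end{definition}

We fix stable buds $\Sigma_+$ and $\Sigma_-$. We assume that the closed regions bounded by them lie in $\Omega$ and meet only at the origin, which is the south pole of $\Sigma_+$ and the north pole of $\Sigma_-$. We also assume that the contact is non-degenerate:
\[\bar H:=\tfrac12\big(H_{\Sigma_+}(0)+H_{\Sigma_-}(0)\big)>0 .\]
A \emph{waist} of an axisymmetric surface is a parallel circle along which the tangent planes are vertical.

\begin{theorem}\label{thm}
Let $\bar H<C_0$ and $\eta>0$. There is a non-empty set $\mathcal P$ of smooth, embedded, axisymmetric spheres in $\Omega$, open among such surfaces in the $C^4$-topology, such that the following holds for every $\Gamma_0\in\mathcal P$.
\begin{enumerate}[\rm(i)]
\item The solution of \eqref{sys} exists and is smooth and embedded for all $t>0$. It stays within Hausdorff distance $\eta$ of $\Sigma_+\cup\Sigma_-$.
\item As $t\to\infty$, $\Gamma_t$ converges to the union of two stable buds $\Sigma_\pm^\infty$ which touch at a single point. The convergence holds in Hausdorff distance, and in $C^1\cap H^2$ away from that point.
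\item The surface $\Gamma_t$ has a waist of radius $r(t)\to0$. Centered at this waist and dilated by $1/r(t)$, it converges in $C^1_{loc}$ to the catenoid $\rho=\cosh z$.
\item Let $\bar H_\infty\in(0,C_0)$ be the average of the mean curvatures of $\Sigma^\infty_\pm$ at their point of contact. Then
\begin{equation}\label{law}
\lim_{t\to\infty}\frac{\log^2r(t)}{t}=\frac{4\kappa\,\bar H_\infty^2\,(C_0-\bar H_\infty)}{3\mu_b},
\end{equation}
and $F(\Gamma_t)-F(\Sigma_+^\infty)-F(\Sigma_-^\infty)=\big(4\pi\kappa(C_0-\bar H_\infty)+o(1)\big)\,r(t)$.
\end{enumerate}
\end{theorem}

In particular, the curvature is unbounded and $\Gamma_t$ has no limit of its own topological type. The rate \eqref{law} depends neither on the membrane viscosity nor on the container.

The set $\mathcal P$ is defined in Section \ref{boot}. It consists of \emph{prepared} surfaces: they have a thin waist, their halves are close to stable buds, and $\Ray\le Mr/|\log r|$. The next result shows that the neck condition is the dynamical threshold.

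\begin{theorem}\label{thm:open}
Let $\bar H>C_0$. There are $r_1,C>0$ and prepared surfaces of arbitrarily small waist radius $r(0)$. Every solution starting from a prepared surface remains smooth until its waist radius reaches $r_1$. This happens at a time between $C^{-1}\log^2r(0)$ and $C\log^2r(0)$.
\end{theorem}

By Appendix \ref{app:buds}, there are stable buds arbitrarily close to every round sphere. Hence, in a large enough container, Theorem \ref{thm} applies to every $C_0>0$ and to nearly spherical buds of any radii with $1/R_++1/R_-<C_0$. We do not treat non-axisymmetric perturbations, inward buds, or the case $\bar H=C_0$.

\section{Parametrization}\label{param}
We use the mean curvature, as a function of area, as the main coordinate. This makes the energy quadratic and builds in the inextensibility.

\subsection{Profile curves}
Let $X=(\rho,z)$ be a profile curve with arc length $s$ and unit tangent $\mathsf t=(\cos\psi,\sin\psi)$. We use the label $a$ given by $da=\rho\,ds$, and write a prime for $d/da$. With $k=\sin\psi/\rho$ and $j=\rho\sin\psi$ we have
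\begin{equation}\label{ode}
\rho\rho'=\cos\psi,\qquad z'=k,\qquad \rho\psi'+k=H,\qquad j'=H\cos\psi .
\end{equation}
The enclosed volume is $\pi\int j\,da$.

Let a dot denote a variation at fixed $a$, and put $\omega=\dot\psi$, $e=\dot\rho/\rho$, $\alpha=\rho\omega$, $\beta=\rho^2e$. Then
\begin{equation}\label{lin}
\begin{gathered}
\alpha'=\dot H+(2k-H)e,\qquad\beta'=-k\alpha,\qquad \pa_tj=\alpha\cos\psi+k\beta,\\
\pa_s\dot X=\omega\,\mathsf t^\perp-e\,\mathsf t,\qquad|\nabla_\Gamma\dot X|^2=\omega^2+2e^2,
\end{gathered}
\end{equation}
where $\pa_tj$ stands for the variation of $j$. The principal rates of strain are $\pm e$.

On a closed surface, each $\alpha\in C_c^\infty$ with $\int k\alpha\,da=0$ determines a variation through \eqref{lin} and $\beta(0)=0$. We call such variations \emph{elementary}.

On a stable bud some elementary variation changes the volume. Indeed, $H$ is not constant, by Alexandrov's theorem. So there is an axisymmetric normal speed $w$, vanishing near the poles, with $\int Hw=0\ne\int w$. Adding a tangential field makes it inextensible.

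\begin{lemma}\label{EL}
Consider a closed axisymmetric surface with $H\in L_2$. Let $m=H-C_0$ and $f_1,f_2\in L_2$. Suppose that $\int(m\dot H-f_1\omega-f_2e)\,da=0$ for all elementary variations with $\int\pa_tj\,da=0$. Then there are a constant $\varpi$ and a function $\sigma$ such that
\begin{equation}\label{el}
m'=\sigma k-\varpi\cos\psi-f_1/\rho,\qquad\sigma'=\big(m(H-2k)-f_2\big)/\rho^2-\varpi k .
\end{equation}
\end{lemma}
\begin{proof}
There is $\varpi$ such that the integral equals $\varpi\int\pa_tj$ for all elementary variations. Let $\sigma$ solve the second equation. Since $\int\sigma'\beta=\int\sigma k\alpha$, the distribution $-m'+\sigma k-\varpi\cos\psi-f_1/\rho$ annihilates every $\alpha$ with $\int k\alpha=0$. It is therefore a constant multiple of $k$, and we absorb the constant into $\sigma$.
\end{proof}

\subsection{One bud}
Let $\Sigma$ be a stable bud. After a dilation, which rescales $C_0$, its area is $2\pi$, so that $a\in[0,1]$. Given $r$ and $H\in L_2(0,1)$, we solve \eqref{ode} separately on the two halves of $[0,1]$. On $[\frac12,1]$ we start from $(\rho,\psi)(1)=(0,\pi)$. On $[0,\frac12]$ we start from $(\rho,\psi)(0)=(r,\pi/2)$ if $r\neq0$, and from $(0,0)$ if $r=0$. Put $\varrho=(|r|^2+a)^{1/2}$.

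\begin{lemma}\label{shoot}
There is $\delta>0$ such that these solutions exist and are holomorphic in the complex domain $0<|r|<\delta$, $|\arg r|<\delta$, $\|H-H_\Sigma\|<\delta$. As $r\to0$ they converge, locally uniformly in $a>0$, to the solutions for $r=0$. Moreover $|\rho|\asymp\varrho\sqrt{1-a}$ and $|\psi|+\|k\|\le C$. Their derivatives satisfy
\begin{align}
\|\omega\|_\infty+\|e\|_\infty+\|\omega/\rho\|+\|e/\rho\|&\le C\|\dot H\|&&\text{if }\dot r=0,\label{dH}\\
\|\alpha\|_\infty+\|e\|+\|\rho e\|_\infty&\le C|\dot r|&&\text{if }\dot H=0.\label{dr}
\end{align}
\end{lemma}
\begin{proof}
For real $r\ge0$, let $(\rho_c,\psi_c)$ be the solution with $H=0$. It is a catenoid or a plane, with $\rho_c\asymp\varrho$, $k_c=r/\rho_c^2$ and $\|k_c\|\le C$. Write $\rho=\rho_c\exp\phi_1$ and $\psi=\psi_c+\phi_2$. On $[0,a_0]$, system \eqref{ode} with initial radius $\tilde r$ becomes
\begin{align*}
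\rho_c^{-2}\Big(\tfrac12\rho^2-\tfrac12\tilde r^2-\int_0^a\cos\psi\Big)&=0,\\
\rho_c^{-1}\Big(\rho\phi_2-\int_0^a\Big(H+\frac{k_c\rho}{\rho_c}+\frac{\phi_2\cos\psi-\sin\psi}{\rho}\Big)\Big)&=0 .
\end{align*}
The left hand sides define a holomorphic, uniformly bounded, $L_\infty$-valued function of $(\phi,\tilde r/r-1,H)$ on the unit ball of $L_\infty^2\times\C\times L_2$. For $r=0$ we take $\tilde r=0$ and omit the second variable. The derivative in $\phi$ at the origin is $I+K$, where
\[K\phi=\Big(\rho_c^{-2}\int_0^ak_c\rho_c\phi_2,\ -2\rho_c^{-1}\int_0^ak_c\phi_1\Big),\qquad|K\phi(a)|^2\le C\int_0^ak_c^2|\phi|^2 .\]
Hence $\|K^n\|^2\le C^n/n!$, and $I+K$ has a uniformly bounded inverse. The implicit function theorem gives a unique small solution. It is holomorphic in the data, and
\begin{equation}\label{cat}
\|\phi\|_{L_\infty(0,a_0)}\le C\big(\|H\|_{L_2(0,a_0)}+|\tilde r/r-1|\big)
\end{equation}
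whenever the right hand side is small. The constants do not depend on $r$ or $a_0$. We fix $a_0$ so that $\|H_\Sigma\|_{L_2(0,a_0)}$ is small.

Since $k=\rho^{-2}(r+\int_0^aH\cos\psi)$, Hardy's inequality gives $\|k\|\le C$. The supremum bounds in \eqref{dH} are Cauchy estimates. They imply $\|\alpha'\|\le C\|\dot H\|$ and $|e/\rho|\le C\|\dot H\|\,a^{-1}\int_0^a|k|$. Hardy's inequality then yields the rest of \eqref{dH}.

For $\dot r=1$ and $\dot H=0$ we have $\alpha(0)=0$ and $e=\rho^{-2}(r-\int_0^ak\alpha)$. Therefore
\[|\alpha(a)|^2\le C\|e\|^2_{L_2(0,a)}\le C+C\int_0^a|k|^2|\alpha|^2 ,\]
and \eqref{dr} follows from Gronwall's lemma.

By \eqref{dr}, the solutions have a limit as $r\to0$. It solves the integral equations for $r=0$, so it is the solution for $r=0$. On $[a_0,\frac12]$ the equations are regular and all assertions propagate. The interval $[\frac12,1]$ is treated like the case $r=0$.
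\end{proof}

Let $\mathcal G(r,H)\in\C^3$ consist of the jumps of $\rho$ and $\psi$ at $a=\frac12$ and of the volume $\pi\int j$. Then $|\pa_r\mathcal G|\le C$, so $\mathcal G(r,\cdot)=\mathcal G(0,\cdot)+O(r)$.

The derivative $\pa_H\mathcal G(0,H_\Sigma)$ is onto. Indeed, prescribing $\alpha$ independently on the two sides of $\frac12$ produces arbitrary jumps, and an elementary variation changes the volume. Let $\mathcal T$ be its kernel, and let $\zeta_1,\zeta_2,\zeta_3\in C_c^\infty(0,1)$ span a complement.

By the implicit function theorem, the solutions of $\mathcal G(r,H)=(0,0,V)$ near $H_\Sigma$ are exactly
\[H=H_\Sigma+\xi+\sum_ic_i(r,V,\xi)\,\zeta_i,\qquad\xi\in\mathcal T .\]
The $c_i$ are holomorphic, and $|\pa_rc_i|\le C$. For real data we obtain a surface with waist radius $r$ which, together with the waist disc, encloses the volume $V$. A dilation by $\sqrt A$ produces such surfaces of area $2\pi A$. We keep the label $a\in[0,1]$ under this dilation.

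At $r=0$ and $H=H_\Sigma$, the Hessian of $F$ in $\xi$ is coercive. To see this, let $\dot\xi$ belong to the dense subspace $\mathcal T\cap C_c^\infty(0,1)$. The corresponding curve consists of smooth closed surfaces of fixed area and volume. So the Hessian equals $\mathcal Q(w)$, where $w$ is the normal speed. Definition \ref{bud} and G\aa rding's inequality give $\mathcal Q(w)\ge c\operatorname{dist}_{H^2}(w,\R\nu_z)^2$. On the other hand, $\dot\xi$ is the material derivative of $H$ under the inextensible field with normal part $w$. This is a second order expression in $w$ which vanishes for $w=\nu_z$. Thus $\|\dot\xi\|\le C\operatorname{dist}_{H^2}(w,\R\nu_z)$, which proves the claim.

By Definition \ref{bud} and the implicit function theorem, $\Sigma$ belongs to a smooth family of stable buds parametrized by $(A,V)$. In our coordinates they are the unique critical points $\xi_*(A,V)$ of $F$ at $r=0$, and $\xi_*$ is holomorphic. From now on we measure $\xi$ from $\xi_*(A,V)$.

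\subsection{Two buds}
We apply this construction to $\Sigma_+$ and, after a reflection, to $\Sigma_-$. We join the two halves $\Gamma^\pm$ along a common waist at height $z_0$. This gives surfaces $\Gamma(x)$ of class $C^1\cap H^2$, where
\[x=(r,y,\xi),\qquad y=(A_+,A_-,V_+,V_-,z_0),\qquad \xi=(\xi_+,\xi_-).\]
For $r=0$ and $\xi=0$ we obtain two touching stable buds $\Sigma_\pm(y)$. Let $H_\pm(y)$ be their mean curvatures at the point of contact, and $\bar H(y)$ the average. Let $y^0$ correspond to $\Sigma_\pm$, and put $\F(x)=F(\Gamma(x))$.

We work in the set
\[\B=\big\{x\,:\,0<r\le r_1,\ |y-y^0|\le\eta_1,\ \|\xi\|\le\sqrt r\big\}\]
with small $r_1,\eta_1$. In $\B$, the function $H$ differs from that of $\Sigma_\pm(y)$ by $O(\sqrt r)$ in $L_2$. The symbol $o(1)$ refers to $r\to0$, uniformly in $\B$. We abbreviate
\[L=|\log r|,\qquad\ell=\sqrt{rL},\qquad\epsilon=\sqrt{r/L},\qquad\lambda=1+\log(\varrho/r),\qquad d=r\lambda+\varrho^2 .\]
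The last two are functions on $\Gamma$. Distinguishing the cases $\varrho\le r^{3/4}$ and $\varrho\ge r^{3/4}$ shows that $\varrho\le Cd/\ell$. Also $\int_\Gamma dA/d\le CL$.

By Lemma \ref{shoot}, $\Gamma$ is $C^1$-close to $\Sigma_\pm(y)$ where $\varrho\gg r$. By \eqref{cat},
\begin{equation}\label{blow}
(\Gamma-z_0\ez)/r\ \text{ converges to the catenoid in $C^1_{loc}$ as } r\to0 .
\end{equation}
Near the neck we have $\rho\asymp\varrho\asymp r+s$. There $j=r+\int H\rho\,d\rho$, which gives
\[\sin\psi=r/\rho+H_\pm\rho/2+O(\sqrt r+\rho^3).\]
Hence, for a small fixed $\rho_0$, the two sheets are graphs $z_\pm(\rho)$ over $2r\le\rho\le\rho_0$. The gap $h=z_+-z_-$ satisfies
\begin{equation}\label{gap}
h=2r\log(\rho/r)+\tfrac12\bar H\rho^2+O(r+\sqrt r\rho+\rho^4),\qquad h\asymp d,\qquad|\pa_\rho z_\pm|\le Ch/\rho .
\end{equation}
For $\rho/r$ bounded, the lower bound on $h$ comes from \eqref{blow}. In particular, $\Gamma$ is embedded. Every ball of radius $c\,d(X)$ centered at a point $X\in\Gamma$ meets $\Gamma$ in a single, uniformly Lipschitz graph.

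\begin{proposition}\label{energy}
Put $\gamma(y)=4\pi\kappa(C_0-\bar H(y))$. In $\B$ we have
\[\pa_r\F=\gamma+o(1),\qquad\|\pa_\xi\F(r,y,0)\|\le Cr,\qquad\pa_\xi^2\F\ge c,\qquad|\pa_r^2\F|\le C/r .\]
All other first and second derivatives of $\F$ are bounded. Moreover, on the upper sheet and for $2r\le\rho\le\rho_0$,
\begin{equation}\label{drX}
\pa_rX=\big(O(1),\ \log(\rho/r)+O(1)\big).
\end{equation}
The mirror image of this formula holds on the lower sheet.
\end{proposition}
\begin{proof}
Both $\F$ and $\pa_r\F$ are bounded in the complex domain. So Cauchy's estimates, together with the facts at $r=0$ proved above, give all assertions on $\F$ except the first.

Consider the variation $\pa_r$ on one half. Its $\dot H$ is a bounded combination of the $\zeta_i$. By \eqref{ode}, \eqref{dH} and \eqref{dr},
\begin{equation}\label{dj}
|\pa_rj-1|\le C\int_0^a\big(|\dot H|+|H||k||\alpha|\big)\le C(\sqrt a+\sqrt r).
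\end{equation}
By \eqref{lin}, $\pa_s\dot z=(\pa_rj)/\rho-2e\sin\psi$. Here $\int|e\sin\psi|\,ds\le C\|e\|\|k\|\le C$. This proves \eqref{drX}.

Now let $r\to0$ along a sequence in $\B$. After passing to a subsequence, $y$ and $\dot H$ converge, and $(\alpha,\beta)$ converges locally uniformly on $(0,1)$. The limit solves \eqref{lin} on the bud $\Sigma_\pm(y)$ and does not change the volume. By \eqref{dH}, \eqref{dr} and \eqref{dj}, the pair $(\alpha,\beta)$ tends to $(1,0)$ at the point of contact and to $(0,0)$ at the other pole.

Lemma \ref{EL} applies to the bud with $f_1=f_2=0$. Since the bud is smooth, $(H-2k)/\rho^2$ is bounded, and so is $\sigma$. From \eqref{lin} and \eqref{el} we get
\[m\dot H-\varpi\,\pa_tj=(m\alpha+\sigma\beta)' .\]
Integrating, we find that this half contributes $\kappa\int m\dot H\,dA=2\pi\kappa(C_0-H_\pm)$ to the limit of $\pa_r\F$. Adding the two halves gives $\gamma$.
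\end{proof}

\subsection{Velocities}
A \emph{tangent vector} is a vector $\dot x=(\dot r,\dot y,\dot\xi)$ with $\dot A_+=-\dot A_-=:\dot A$ and $\dot V_+=-\dot V_-=:\dot V$. We call it \emph{slow} if $\dot\xi=0$. Put
\[p=|\dot y|+\|\dot\xi\|,\qquad q=|\dot r|,\qquad N(\dot x)^2=\frac{\dot r^2}{\epsilon^2}+\frac{\dot A^2}{r^2}+\frac{\dot V^2}{r^3}+\dot z_0^2+\|\dot\xi\|^2 .\]
By Lemma \ref{shoot}, the velocity $\dot X$ at fixed label satisfies
\begin{equation}\label{vel}
\begin{gathered}
|\nabla_\Gamma\dot X|\le C(p+q/\varrho),\qquad\|\dot\rho/\rho\|\le C(p+q),\\
|\dot X-\dot z_0\ez|\le C(p\varrho+q\lambda).
\end{gathered}
\end{equation}

A material circle keeps the area $2\pi A_\pm(1-a)$ between itself and the far pole. The material velocity is therefore
\[v=\dot X+\dot AJ,\qquad J=\pm(1-a)\,\mathsf t/\rho\ \text{ on }\Gamma^\pm .\]
It is continuous at the waist, satisfies $\DIV v=0$, and has zero total flux. The field $J$ is tangential, and
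\begin{equation}\label{J}
|J|\le C/\varrho,\qquad\|\nabla_\Gamma J\|\le C/r,\qquad\|J_\rho/\rho\|\ge c/r .
\end{equation}

The upper bounds in \eqref{vel} and \eqref{J} persist on the complex polydisc $|\tilde r-r|<cr$, $|\tilde y-y|+\|\tilde\xi-\xi\|<c$. By Cauchy's estimates, \emph{one more differentiation in the direction $\dot x$ multiplies them by $C(p+q/r)$}.

We measure vector fields on $\Gamma$ by
\[[v]^2=\int_\Gamma\big(|\nabla_\Gamma v|^2+|v|^2/d\big)\,dA .\]
Then $[\dot X-\dot z_0\ez]\le C(p+L^{3/2}q)$, $[J]\le C/r$ and $[\ez]\le C\sqrt L$. Let $\dot v=\ddot X+\dot A\dot J$ be the derivative of $v$ in the direction $\dot x$. It follows that
\begin{equation}\label{acc}
[v]\le C\sqrt L\,N,\qquad[\dot v]\le C\Lambda N,\qquad\text{where }\Lambda:=p/\ell+q/r\le CN/\ell .
\end{equation}

\section{Linear analysis}\label{linear}
Fix $x\in\B$. In this section all functions and fields are axisymmetric. Auxiliary fields are made so by averaging.

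Let $v\in H^1(\Gamma,\R^3)$ satisfy $\DIV v=0$ and have zero total flux. Let $U_v$ minimize the Dirichlet integral among the solenoidal extensions of $v$ in $H^1_0(\Omega)$. Put $e_v=v_\rho/\rho$ and
\[g(v):=B(U_v,U_v)=\mu_b\|\nabla U_v\|^2+4\mu\|e_v\|_{L_2(\Gamma)}^2 .\]
We also write $g(\cdot,\cdot)$ for the associated bilinear form. We apply $g$ to tangent vectors through their material velocities.

\subsection{Thin film}
Let $\mathcal S(\rho)$ be the part of the exterior fluid between the two sheets which lies within distance $\rho\le\rho_0$ of the axis. Let $\mathcal C(\rho)$ be its cylindrical boundary. The waist disc $\Delta$ divides the interior into two chambers $\Omega^\pm$. For functions $f$ on $\Omega$ and fields $v$ on $\Gamma$ put
\[Q_f(\rho)=\int_{\mathcal S(\rho)}f,\quad n_f=\int_{\Omega^+}f,\qquad Q_v(\rho)=-\int_{\Gamma\cap\pa\mathcal S(\rho)}v\cdot\nu,\quad n_v=\int_{\Gamma^+}v\cdot\nu .\]
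The dissipation of a Poiseuille flow with flux $Q$ is $\mu_b|Q|_*^2$, where
\[|Q|_*^2=\frac6\pi\int_{2r}^{\rho_0}\frac{Q(\rho)^2}{\rho\,h^3}\,d\rho .\]
From \eqref{gap} we obtain
\begin{equation}\label{table}
|\rho^3|_*+|\rho\,d|_*\le C\sqrt L,\qquad|\rho^2\lambda|_*\le C/\epsilon .
\end{equation}

Every $W\in H^1_0(\Omega)$ with trace $w$ on $\Gamma$ satisfies
\begin{equation}\label{flux}
\Big|\int_{\mathcal C(\cdot)}|W|\Big|_*\le C\big([w]+\|\nabla W\|\big),\qquad\int_\Delta|W|\le Cr^{3/2}\|\nabla W\| .
\end{equation}
The first inequality follows by integrating $\pa_zW$ across the gap. The second follows from the scale invariant $L_4$ trace inequality.

There is a linear operator $\Z$, extending fields on $\Gamma$ to fields of compact support in $\Omega$, such that
\begin{equation}\label{ext}
\|\nabla\Z v\|\le C[v],\qquad\|\nabla\Z v\|_\infty\le C\sup_\Gamma\big(|\nabla_\Gamma v|+|v|/d\big).
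\end{equation}
To construct it, cover $\Gamma$ by balls of radius $c\,d$ with bounded overlap. In each ball extend $v$ constantly in the direction of the graph, and combine these extensions by a partition of unity.

\begin{lemma}\label{div}
Let $f\in L_2(\Omega)$ have mean zero on both components of $\Omega\setminus\Gamma$. Then $f=\Div Y$ for some $Y\in H^1_0(\Omega\setminus\Gamma)$ with
\[\|\nabla Y\|\le|Q_f|_*+C\big(\|f\|+r^{-3/2}|n_f|\big).\]
\end{lemma}
\begin{proof}
We use Bogovskii's theorem in the following form \cite{ADM,DRS}. On a John domain, every $f\in L_2$ of mean zero is the divergence of an $H^1_0$-field with $\|\nabla Y\|\le C\|f\|$, where $C$ depends only on the John constant.

In the interior, we first remove the flux $n_f$ through $\Delta$ by a field supported in a ball of radius $r/2$. This costs $Cr^{-3/2}|n_f|$. We then apply the theorem in $\Omega^+$ and in $\Omega^-$. These are John domains with uniform constants, because near the neck one can move to the axis and then along it.

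In the exterior, take a cut-off function $\chi$ supported in $(2r,\rho_0)$, with $\chi=1$ on $[3r,\rho_0/2]$, $0\le\chi\le1$ and $|\pa_\rho\chi|\le C/\rho$. In the film put
\[Y_1=\chi\,\frac{Q_f}{2\pi\rho}\,\frac{6(z_+-z)(z-z_-)}{h^3}\,\mathbf e_\rho .\]
Then $\|\pa_zY_1\|\le|Q_f|_*$. By \eqref{gap}, all other components of $\nabla Y_1$, and hence $\Div Y_1$, are bounded by $C(|\pa_\rho Q_f|+|Q_f|/\rho)/(\rho h)$. The Cauchy--Schwarz inequality gives
\[r^{-3}Q_f(2r)^2+\int\frac{(\pa_\rho Q_f)^2}{\rho h}\,d\rho\le C\|f\|^2 .\]
Since $\rho h$ is comparable to an increasing function, Hardy's inequality gives the same bound for $\int Q_f^2/(\rho^3h)\,d\rho$. So these components have $L_2$-norm at most $C\|f\|$.

The remainder $f-\Div Y_1$ has integral zero over $\mathcal S(\rho)$ for every $\rho\in[3r,\rho_0/2]$. We split the exterior into $\mathcal S(3r)$, rings of width comparable to $h$, and the complement of $\mathcal S(\rho_0/2)$. The remainder has mean zero on each piece. The first and the last piece are uniformly Lipschitz after scaling, so Bogovskii's theorem applies to them. In a ring we solve for $\rho Y$ on the two-dimensional cross section, which is uniformly Lipschitz after scaling. The total cost is $C\|f\|$.
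\end{proof}

We apply the lemma to $f=\Div\Z v$ and use \eqref{flux}. This gives
\begin{equation}\label{upper}
\sqrt{g(v)}\le\sqrt{\mu_b}\,|Q_v|_*+C\big([v]+r^{-3/2}|n_v|\big).
\end{equation}

Conversely, the flux of $U_v$ through $\mathcal C(\rho)$ is $-Q_v(\rho)$. On an interval of length $h$, the error of the trapezoidal rule for $\int\phi$ is at most $(h^3/12)^{1/2}\|\pa_z\phi\|$. We apply this to the radial component of $U_v$ and use $\rho^2\le Ch$. For every interval $I\subset(2r,\rho_0)$ we obtain
\begin{equation}\label{lower}
|1_IQ_v|_*\le\|\nabla U_v\|+C\|e_v\|_{L_2(\Gamma\cap\{\rho\in I\})},
\end{equation}
where the last norm is taken over the two sheets.

\subsection{Dissipation}
\begin{proposition}\label{metric}
Put $\Theta(y)=6\pi\mu_b/\bar H(y)^2$ and $G=g(\pa_r)$. The following hold in $\B$.
\begin{enumerate}[\rm(i)]
\item $g(\dot\xi)\le C\|\dot\xi\|^2$.
\item $G=(\Theta+o(1))\,L/r$.
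\item $N(\dot x)^2\le Cg(\dot x)$ for slow $\dot x$, and $g(\pa_r,\dot y)^2\le o(1)\,G\,g(\dot y)$.
\end{enumerate}
\end{proposition}
\begin{proof}
(i) Here $n_v=0$ and $[v]\le C\|\dot\xi\|$, and $v$ vanishes at the waist. On each sheet, $\rho\asymp r+s$ and $|v|\le\int_0^s(|\omega|+|e|)\,ds$. Using $h\ge c\rho^2$, Hardy's inequality twice, and \eqref{dH}, we get
\[|Q_v|_*^2\le C\int\frac{Q_v^2}{\rho^7}\,d\rho\le C\sum_\pm\int\frac{|v|^2}{\rho^3}\,ds\le C\sum_\pm\int\frac{\omega^2+e^2}{\rho}\,ds\le C\|\dot\xi\|^2 .\]
The claim follows from \eqref{upper}.

(ii) For $\dot x=\pa_r$, formula \eqref{drX} gives $Q_v=2\pi\rho^2(\log(\rho/r)+O(1))$. The range $\rho\le r^{3/4}$ contributes $O(1)$ to $|Q_v|_*^2$.

In the range $I=(r^{3/4},\rho_0)$ we substitute $\rho=\ell\tau$. For fixed $\tau$ we have $h/\ell^2\to1+\bar H\tau^2/2$ and $Q_v/(\ell^2L)\to\pi\tau^2$. Moreover, $h\ge c\ell^2(1+\tau^2)$ and $|Q_v|\le C\ell^2L\tau^2$ on $I$. By dominated convergence,
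\[|1_IQ_v|_*^2=(1+o(1))\,\frac{6\pi L}r\int_0^\infty\frac{\tau^3\,d\tau}{(1+\bar H\tau^2/2)^3}=(1+o(1))\,\frac{6\pi L}{\bar H^2r}.\]
Since $n_v=0$, $[v]\le CL^{3/2}$ and $\|e_v\|\le C$, the claim follows from \eqref{upper} and \eqref{lower}.

(iii) Let $\dot x$ be slow. Neither $\ez$ nor $J$ contributes to $Q_v$. By \eqref{vel} and \eqref{table}, the components $\dot A$ and $\dot V$ contribute at most $C\sqrt L(|\dot A|+|\dot V|)=o(N)$ to $|Q_v|_*$. On the part of the sheets where $\rho\in I$,
\[\|e_v\|\le C\big(|\dot r|+r^{-3/4}|\dot A|+|\dot V|\big)=o(N).\]
Thus \eqref{lower} gives
\begin{equation}\label{slowr}
(1-o(1))\sqrt G\,|\dot r|\le\sqrt{g(\dot x)}+o(N).
\end{equation}

We bound the other components in the same way. By \eqref{vel} and \eqref{J}, $|\dot A|/r\le C\|e_v\|+o(N)$. The trace inequality on a fixed portion of $\Gamma^+$ gives $|\dot z_0|\le C\|\nabla U_v\|+o(N)$. Finally, $n_v=\dot V+\pi r^2\dot z_0$ is the flux of $U_v$ through $\Delta$, so \eqref{flux} gives $r^{-3/2}|\dot V|\le C\|\nabla U_v\|+o(N)$. Adding the four estimates yields $N^2\le Cg$.

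Now \eqref{slowr} reads $g(\pa_r+\tau\dot y)\ge(1-o(1))G$ for all $\tau\in\R$. Minimizing over $\tau$ proves the last assertion.
\end{proof}

The next estimate controls the dependence of $g$ on the shape. It is essential that its constant does not depend on $r$.

\begin{proposition}\label{shape}
Let $x(t)$ be a $C^2$ curve in $\B$ whose velocity $\dot x$ at $t=0$ is a tangent vector. Keep $\dot x$ fixed, and write $g=g_{x(0)}(\dot x)$ and $N=N(\dot x)$. Then, as $t\to0$ from either side,
\[g_{x(t)}(\dot x)\le g+C\,\frac{\sqrt g\,N}{\ell}\big(\sqrt L\,N+\sqrt g\big)\,|t|+o(|t|).\]
\end{proposition}
\begin{proof}
Let $X_t$ be the parametrization of $\Gamma(x(t))$, and let $v_t$ be the material velocity of $\dot x$ at $x(t)$. We regard both as functions on $\Gamma=\Gamma(x(0))$ through the labels.

We extend $X_t-X_0$ to $\Omega$, using a fixed cut-off for the translation by $z_0(t)-z_0(0)$ and the operator $\Z$ for the rest. This yields bi-Lipschitz maps $\Phi_t=\mathrm{id}+tZ+o(t)$ of $\Omega$ with $\Phi_t\circ X_0=X_t$. By \eqref{vel}, \eqref{ext} and $\varrho\le Cd/\ell$, we have $\|\nabla Z\|_\infty\le C\Lambda$.

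Let $U=U_{v_0}$ and $Z_2=\Z\dot v$, so that $\|\nabla Z_2\|\le C\Lambda N$ by \eqref{acc}. The field
\[u_t=\big(U+\Z(v_t-v_0)\big)\circ\Phi_t^{-1}\]
has the required boundary values. In $L_2$,
\[\det\nabla\Phi_t\,(\Div u_t)\circ\Phi_t=tf+o(t),\qquad f=\Div Z_2-\operatorname{tr}(\nabla U\,\nabla Z).\]
The function $f$ has mean zero on both sides of $\Gamma$, and $\|f\|\le C\Lambda(N+\sqrt g)$.

The integral of $f$ over a region is the derivative at $t=0$ of the flux of $u_t$ out of the image of that region under $\Phi_t$. A piece of the boundary lying in the fluid contributes at most $\int(|Z_2|+C\Lambda|U|)$.

For $\mathcal S(\rho)$, the field $J$ has no flux through the membrane at any time. By \eqref{vel} and $p+q/\rho\le C\Lambda d/\rho$, the membrane therefore contributes at most
\[C\int_{\Gamma\cap\pa\mathcal S(\rho)}\big(|\ddot X|+|\dot X||\nabla_\Gamma\dot X|\big)\,dA\le C\Lambda\big(p\rho^3+q\rho^2\lambda+p\rho\,d\big).\]
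With \eqref{table}, \eqref{flux} and \eqref{acc} we conclude that $|Q_f|_*\le C\Lambda(\sqrt LN+\sqrt g)$.

For $\Omega^+$, the flux through the membrane is $\dot V+\pi r(t)^2\dot z_0$. Its derivative is at most $Cr^2\Lambda N$. Hence $r^{-3/2}|n_f|\le C\Lambda(N+\sqrt g)$, by \eqref{flux}.

Let $Y$ be the field given by Lemma \ref{div} for this $f$. Then $u_t-t\,Y\circ\Phi_t^{-1}$ becomes solenoidal after a further correction of size $o(t)$ in $H^1$. We use it as a competitor for $U_{v_t}$. The derivative of its Dirichlet integral at $t=0$ is
\[\int_\Omega\Big(2\langle\nabla U,\nabla Z_2-\nabla Y-\nabla U\nabla Z\rangle+|\nabla U|^2\Div Z\Big)\,dx .\]
This is bounded by $C\sqrt g\,\Lambda(\sqrt LN+\sqrt g)$.

The derivative of $\|e_{v_t}\|^2$ is bounded by $C\sqrt g\,([\dot v]+\Lambda\sqrt g)$. Since $\Lambda\le CN/\ell$, the proof is complete.
\end{proof}

\section{Regularity}\label{reg}
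\begin{lemma}\label{ell}
There is $\theta>0$ with the following property. Let $x\in\B$, and suppose that $dF(v)^2\le\theta r\,g(v)$ for all volume preserving elementary variations $v$ of $\Gamma(x)$. Then $|H|\le1/(2r)$ at the waist. Moreover, $\Gamma(x)$ is of class $H^3$, with a bound depending only on a lower bound for $r$.
\end{lemma}
\begin{proof}
We use the label $da=\rho\,ds$ along the whole profile. We normalize $v$ by $v_z=0$ at the waist. Then $|v|\le C\sqrt\lambda\,\|\nabla_\Gamma v\|$ away from the far poles. Also $|n_v|\le C\|\nabla_\Gamma v\|$, since $n_v$ is $\pi$ times the integral of $\pa_tj$ over $\Gamma^+$. So \eqref{upper} gives $g(v)\le Cr^{-3}(\|\omega\|^2+\|e\|^2)$. By the Hahn--Banach theorem, Lemma \ref{EL} applies with
\[\|f_1\|+\|f_2\|\le C\sqrt\theta/r .\]

We test \eqref{el} with functions $\alpha$ of bounded $C^1$-norm supported in a fixed compact part of $\Gamma^+$. First we take $\int k\alpha=0$ and $\int\pa_tj\ge c$, and then $\int k\alpha\ge c$. This bounds $|\varpi|$, and $|\sigma|$ on that part, by $C(1+\sqrt\theta/r)$.

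We have $\|m/\varrho^2\|\le Cr^{-3/2}$ and $\|\varrho^{-2}\|\le C/r$. Integrating the second equation in \eqref{el} up to the neck therefore gives $|\sigma|\le C(r^{-3/2}+\sqrt\theta\,r^{-2})$. Consider the interval of length $r^2$ next to the waist. There $\int|k|\le Cr$, and the average of $|m|$ is at most $Cr^{-1/2}$. The first equation in \eqref{el} now shows that
\[|m|\le C\big(r^{-1/2}+\sqrt\theta/r\big)\]
on this interval. For small $\theta$ and $r_1$ this proves the first assertion.

From now on, constants may depend on a lower bound for $r$. Away from the far poles, \eqref{el} shows that $m\in H^1$. Let a far pole be at $a=0$, and fix a small $a_1>0$. The dual Hardy inequality gives
\[\|\sigma\|_{L_2(a,a_1)}\le C+C\|m(H-2k)\|_{L_2(a,a_1)} .\]
Consequently
\[m(a)^2\le C|\log a|+C\int_a^{a_1}(H-2k)^2\,m^2 .\]
Gronwall's lemma yields $m^2\le C|\log a|$, and then $k^2\le C|\log a|$. Hence $\sigma\in L_2$, and $\pa_sH=\rho m'\in L_2$.

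Thus $H\in H^1(\Gamma)$. On a fixed scale, $\Gamma$ consists of graphs of small slope. The $L_p$-theory of the prescribed mean curvature equation gives a bound in $W^2_4$, and then a bound in $H^3$.
\end{proof}

We next construct surfaces with small dissipation. They are obtained by minimizing $F$ with a penalty on three quantities which the fluid can change only slowly.

\begin{lemma}\label{data}
There is $M_0$ such that, for all small $r_0$, there is a smooth surface $\Gamma(x)$ with $r\asymp r_0$, $|y-y^0|\le Cr_0$, $\|\xi\|<\sqrt r$ and $\Ray<M_0\epsilon^2$.
\end{lemma}
\begin{proof}
Let $L_0,\ell_0,\epsilon_0$ correspond to $r_0$, and put $x_0=(r_0,y^0,0)$. Let $\B_0\subset\B$ consist of the points with $z_0=0$, with the same total area and volume as $x_0$, and with
\[|r-r_0|\le r_0/2,\qquad|y-y^0|\le r_0,\qquad\|\xi\|\le\sqrt{r_0}/2 .\]

\emph{Step 1: Slow quantities.} Put
\[I_1=\frac1{L_0\ell_0^3}\int_{\ell_0}^{2\ell_0}|\mathcal S(\rho)|\,d\rho .\]
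Let $\chi$ be a smooth cut-off function with $\chi=1$ on $[0,2]$ and $\chi=0$ beyond $3$. Each parallel circle of the neck has a certain area and a certain enclosed volume above it. Let $I_2$ and $I_3$ be the averages of these two quantities with respect to the measure $\chi(\rho/r_0)\,dA$ on the neck. The $I_i$ are invariant under vertical translations, and they do not depend on the choice of a waist. We claim that
\begin{equation}\label{dI}
|dI_i(v)|\le C\epsilon_0\sqrt{g(v)},\qquad i=1,2,3 .
\end{equation}

For $I_1$ we have $dI_1(v)=L_0^{-1}\ell_0^{-3}\int Q_v\,d\rho$. So \eqref{dI} follows from \eqref{lower} and the Cauchy--Schwarz inequality.

For $I_2$ and $I_3$, the averaged quantities oscillate by $O(r_0^2)$ over the neck. Hence the change of the weight contributes at most $Cr_0\|e_v\|$. The area above a material circle is constant. The volume above it changes at the rate $\int(U_z-v_z)$, where the integral is taken over the disc spanning the circle. By the $L_4$ trace inequality on the discs and on the neck, the average of this rate is at most $Cr_0^{3/2}\|\nabla U_v\|$. This proves \eqref{dI}.

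\emph{Step 2: Minimization.} Let $\delta$ denote differences between values at $x\in\B_0$ and at $x_0$. Proposition \ref{energy} and \eqref{vel} give
\begin{align*}
\delta\F&\ge c\|\xi\|^2-Cr_0\|\xi\|-C|\delta r|-C|\delta y|,\\
|\delta I_1|&\ge c|\delta r|-C\epsilon_0(\|\xi\|+|\delta y|),\\
|\delta I_2|+|\delta I_3|&\ge c|\delta y|-Cr_0^2 .
\end{align*}
For a large fixed $K$, the functional $\F+K\sum_i|\delta I_i|$ therefore exceeds its value at $x_0$ by at least
\[c\|\xi\|^2+|\delta r|+|\delta y|-C\epsilon_0\|\xi\|-Cr_0^2 .\]

This functional attains its minimum on $\B_0$. Indeed, along a minimizing sequence $H$ converges weakly. By \eqref{ode}, the profiles converge in $C^1$ locally away from the far poles, and the limit is again a point of $\B_0$. The $I_i$ converge, and $F$ is lower semicontinuous. The minimizer $\Gamma^*$ satisfies $\|\xi\|\le C\epsilon_0$ and $|\delta r|+|\delta y|\le C\epsilon_0^2$.

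Let $\Gamma$ be an axisymmetric surface with the same area and volume, sufficiently close to $\Gamma^*$ in $C^1\cap H^2$. We cut it where $\rho$ is minimal on the neck. By \eqref{blow}, this waist has radius $(1+o(1))r_0$, and it is separated from the old one by an area $o(r_0^2)$. The mean curvatures of the two halves are within $C\epsilon_0$ of those of $\Sigma_\pm$ in $L_2$. So a vertical translate of $\Gamma$ belongs to $\B_0$, and
\begin{equation}\label{min}
F(\Gamma^*)-F(\Gamma)\le K\sum_i|I_i(\Gamma)-I_i(\Gamma^*)| .
\end{equation}

\emph{Step 3: Smoothing.} By the implicit function theorem, every volume preserving elementary variation is tangent to a curve of such surfaces. Hence \eqref{dI} and \eqref{min} give $dF(v)^2\le C\epsilon_0^2\,g(v)$. Since $\epsilon_0^2=r_0/L_0$, Lemma \ref{ell} shows that $\Gamma^*$ is of class $H^3$.

Let $\Gamma_t$ be the solution starting at $\Gamma^*$ provided by Proposition \ref{lwp}. For small $t$, \eqref{dI} and \eqref{min} give
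\[\int_0^t\Ray=F(\Gamma^*)-F(\Gamma_t)\le C\epsilon_0\int_0^t\sqrt\Ray .\]
Therefore $\int_0^t\Ray\le C\epsilon_0^2\,t$. For a suitable small $t>0$, the surface $\Gamma_t$ has all the required properties.
\end{proof}

\section{Bootstrap}\label{boot}
Let $M\ge M_0$ be a constant, to be fixed below. A smooth surface $\Gamma(x)$ is called \emph{prepared} if
\[0<r<r_2,\qquad|y-y^0|<\eta_1/2,\qquad\|\xi\|<\sqrt r,\qquad\Ray<M\epsilon^2 .\]
We choose the constants in the order $\eta_1$, $M$, $r_1$, $r_2$. In particular, $M\epsilon^2\le\theta r$ for $r\le r_1$. The set $\mathcal P$ of prepared surfaces is non-empty, by Lemma \ref{data}.

By Lemma \ref{ell}, $\pa_s\psi=H-1/r\ne0$ at the waist of a prepared surface. So the waist, and with it $x$, depends continuously on the surface in the $C^4$-topology. The same is true of $\Ray$, by Appendix \ref{app:lwp}. Hence $\mathcal P$ is open.

Let $\Gamma_t$ be the solution with initial value $\Gamma_0\in\mathcal P$. It is smooth for $t>0$. By \cite[Theorem 1.1]{KL} with $p>6$, it is continuous in $C^4$ up to $t=0$. Let $[0,T)$ be the maximal interval on which
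\[\Gamma_t=\Gamma(x(t)),\quad x(t)\text{ is continuous and lies in the interior of }\B,\quad\Ray<M\epsilon^2 .\]
On $(0,T)$ the waist is non-degenerate, so $x(t)$ is smooth. In this section $x'=(r',y',\xi')$ denotes the time derivative.

An inextensible axisymmetric field is determined by its normal part. Hence the trace of the fluid velocity on $\Gamma_t$ is the material velocity of $x'$. For any tangent vector $w$, the normal part of its material velocity lies in $H^2(\Gamma_t)$, so the usual first variation formula applies. Thus \eqref{weak} becomes
\begin{equation}\label{gf}
g(x',w)=-d\F(w)\ \text{ for all tangent vectors }w,\qquad\Ray=g(x').
\end{equation}
We normalize the dissipation and the fast velocity by
\[E=\Ray/\epsilon^2,\qquad P=\|\xi'\|/\epsilon .\]

\begin{lemma}\label{odi}
On $(0,T)$ we have
\begin{gather}
E+N(x')^2/\epsilon^2\le C_1(1+P^2),\qquad\|\xi\|\le C\sqrt M\,\epsilon,\label{o1}\\
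E'\le-cP^2+C_M\,L^{-1/2},\label{o2}\\
(L^2)'=2\gamma(y)/\Theta(y)+o(1)+O(P).\label{o3}
\end{gather}
The constant $C_1$ does not depend on $M$.
\end{lemma}
\begin{proof}
Let $w=(r',y',0)$ be the slow part of $x'$. The energy does not depend on $z_0$. So Propositions \ref{energy} and \ref{metric} give $|d\F(w)|\le C\epsilon N(w)\le C\epsilon\sqrt{g(w)}$. By \eqref{gf},
\[g(w)=-d\F(w)-g(\xi',w)\le C\epsilon(1+P)\sqrt{g(w)} .\]
This proves the first estimate in \eqref{o1}. Testing \eqref{gf} with $(0,0,\xi)$ gives
\[c\|\xi\|^2-Cr\|\xi\|\le\pa_\xi\F(\xi)\le C\sqrt\Ray\,\|\xi\| ,\]
which proves the second.

Fix $t_0\in(0,T)$ and put $\dot x=x'(t_0)$. Expanding $g(x'(t)-\dot x)\ge0$ and using \eqref{gf}, we find
\[\Ray(t)\ge-2\,d\F_{x(t)}(\dot x)-g_{x(t)}(\dot x),\]
with equality at $t_0$. Let $t\uparrow t_0$ and apply Proposition \ref{shape}. With $N=N(x')$ we obtain
\[\Ray'\le-2\,d^2\F(x',x')+C\,\frac{\sqrt\Ray\,N}{\ell}\big(\sqrt L\,N+\sqrt\Ray\big).\]
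Proposition \ref{energy} gives $d^2\F(x',x')\ge c\|\xi'\|^2-CN^2/L$. Moreover $\sqrt\Ray/\ell\le\sqrt M/L$. Together with \eqref{o1} this yields
\[\Ray'/\epsilon^2\le-2cP^2+C_ML^{-1/2}(1+P^2).\]
Finally, $|(\log\epsilon^2)'|\le2|r'|/r\le C(1+P)/L$. Since $E\le M$, we obtain \eqref{o2} for small $r_1$.

For \eqref{o3} we test \eqref{gf} with $\pa_r$:
\[Gr'=-\pa_r\F-g(y',\pa_r)-g(\xi',\pa_r).\]
We have $\sqrt G\le C/\epsilon$ and $g(y')\le2g(w)+2Gr'^2\le C\epsilon^2(1+P^2)$. By Proposition \ref{metric}, the last two terms are $o(1)(1+P)$ and $O(P)$, respectively. Since $G=(\Theta+o(1))L/r$ and $(L^2)'=-2Lr'/r$, the claim follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm}]
We take $\eta_1$ so small that $\gamma/\Theta\ge c$ in $\B$, and we fix $M=\max(M_0,2C_1)$. Taking $\eta_1$ and $r_1$ small also keeps all surfaces of $\B$ within distance $\eta$ of $\Sigma_+\cup\Sigma_-$.

\emph{Step 1: A priori bounds.} Integrating \eqref{o2} gives, for $0\le s\le t<T$,
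\begin{equation}\label{intP}
\int_s^tP^2\le C+C\int_s^tL^{-1/2} .
\end{equation}
We insert this into \eqref{o3} and use Young's inequality. For small $r_1$ we obtain
\begin{equation}\label{growth}
c(t-s)-C\le L(t)^2-L(s)^2\le C(t-s)+C .
\end{equation}
Hence $r\le r_1/2$ if $r_2$ is small, and $r$ is bounded below on bounded time intervals. Splitting $[0,T)$ into unit intervals and using \eqref{o1}, \eqref{intP} and \eqref{growth}, we get
\begin{equation}\label{drift}
\int_0^TN(x')\,dt\le C\sum_{n\ge0}\exp\Big(-\tfrac12\sqrt{L(0)^2+cn-C}\Big).
\end{equation}
The right hand side is less than $\eta_1/8$ if $r_2$ is small, so $|y-y^0|\le3\eta_1/4$. By \eqref{o1}, $\|\xi\|\le\sqrt r/2$.

If $E$ is close to $M$, then \eqref{o1} gives $P^2\ge\frac12$, and then $E'<0$ by \eqref{o2}. So $E$ stays bounded away from $M$.

\emph{Step 2: Global existence.} Suppose that $T<\infty$. By \eqref{drift}, $x(t)$ converges to an interior point of $\B$ as $t\to T$. Hence $\Gamma_t$ converges in $C^1$ to an embedded surface. By Lemma \ref{ell} it stays bounded in $H^3$, so Proposition \ref{lwp} continues it smoothly beyond $T$. By Lemma \ref{ell} again, the waist is non-degenerate at time $T$, and $x(t)$ continues as well. All the defining inequalities are strict at $T$, which contradicts maximality. This proves (i).

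\emph{Step 3: Asymptotics.} By \eqref{growth}, \eqref{o1} and \eqref{drift}, we have $r\to0$, $\xi\to0$ and $y\to y^\infty$. Assertion (ii) follows with $\Sigma^\infty_\pm=\Sigma_\pm(y^\infty)$, and (iii) is \eqref{blow}.

Since $L\to\infty$, \eqref{intP} gives $\int_0^tP^2=o(t)$, and hence $\int_0^tP=o(t)$. Integrating \eqref{o3} we obtain
\[\lim_{t\to\infty}\frac{L(t)^2}t=\frac{2\gamma(y^\infty)}{\Theta(y^\infty)}=\frac{4\kappa\bar H_\infty^2(C_0-\bar H_\infty)}{3\mu_b}.\]

Finally, Proposition \ref{energy} and $\|\xi\|^2=o(r)$ give $\F(x)-\F(0,y,0)=(\gamma+o(1))r$. We have $|A_\pm'|+|V_\pm'|\le CrN(x')$. Arguing as in \eqref{drift}, we see that $A_\pm$ and $V_\pm$ differ from their limits by $O(Lr^{3/2})=o(r)$. This completes the proof of (iv).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:open}]
Now $\gamma/\Theta\le-c$ in $\B$. Lemma \ref{odi} and \eqref{intP} remain valid, and \eqref{growth} holds with $L(s)^2-L(t)^2$ in the middle. Thus $r$ is bounded below and $T\le CL(0)^2$.

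We count the unit intervals backwards from $T$. This gives \eqref{drift} with $|\log r_1|$ in place of $L(0)$, so the drift of $y$ is small when $r_1$ is small. The bounds on $\xi$ and $E$ are as before. The argument of Step 2 shows that the solution is smooth at time $T$, and that the only possibility is $r(T)=r_1$. For small $r_2$, the two sides of the modified inequality \eqref{growth} give $T\asymp L(0)^2$.
\end{proof}

\appendix
\section{Local solutions}\label{app:lwp}
The local theory in \cite{KL} requires more regularity than Lemma \ref{ell} provides. We therefore prove the version used above.

\begin{proposition}\label{lwp}
Let $\Gamma_0$ be an embedded sphere of class $H^3$ which is not round and bounds a region compactly contained in $\Omega$. Then \eqref{sys} has a local solution, unique in the class specified in the proof. It is continuous in $C^1\cap H^2$ up to $t=0$, is smooth for $t>0$, and preserves axisymmetry.

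Suppose that, as $t\to T<\infty$, the solution is bounded in $H^3$ and converges in $C^1$ to an embedded surface in $\Omega$. Then it extends smoothly beyond $T$.
\end{proposition}
\begin{proof}
We write the surfaces as normal graphs $\Gamma_h$ over a smooth surface $\Gamma_*$ close to $\Gamma_0$. In this proof $h$ denotes the height function. Put
\[E_0=H^{1/2}(\Gamma_*),\qquad E_1=H^{7/2}(\Gamma_*),\qquad E_*=(E_0,E_1)_{4/5,5}=B^{29/10}_{2,5}(\Gamma_*).\]
The embedding $H^3\subset E_*$ is compact, and $E_*\subset H^{14/5}\subset W^2_4$. We restrict $h$ to a small neighborhood of $h_0$ in $E_*$.

\emph{The force.} The mean curvature is $\mathsf a:\nabla^2h+\mathsf b$, where $\mathsf a,\mathsf b$ are smooth functions of the point, of $h$ and of $\nabla h$. So the $L_2(\Gamma_*)$-gradient of $F$ has the form $\mathcal A(h)h+\mathcal E(h)$. Here $\mathcal A(h)=\mathcal L^*\mathsf c\,\mathcal L$ with $\mathcal L=\mathsf a:\nabla^2$ and $\mathsf c>0$. The term $\mathcal E(h)$ contains at most one derivative of expressions quadratic in $\nabla^2h$.

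The coefficients lie in $H^{9/5}$, and $H^{4/5}\cdot H^{4/5}\subset H^{1/2}$. Therefore $\mathcal A(h)\in\mathcal L(H^{7/2},H^{-1/2})$ and $\mathcal E(h)\in H^{-1/2}$ depend smoothly on $h$. By freezing the coefficients, $\mathcal A(h)+1$ is a Fredholm operator of index zero. Being positive, it is invertible.

\emph{The mobility.} Let $\Phi_h$ be the Hanzawa transform of \cite{KL}. We represent $u\in\mathcal K_{\Gamma_h}$ by $u\circ\Phi_h\in H^1_0(\Omega,\R^3)$, together with the pull-back $\hat v\in H^1(\Gamma_*,T\Gamma_*)$ of its tangential part.

In this way $\mathcal K_{\Gamma_h}$ becomes the kernel of an operator with three components. The first is $\det\nabla\Phi_h\,(\Div u)\circ\Phi_h$, which lies in $L_2(\Omega)$ and has mean zero. The second is the surface divergence, in $L_2(\Gamma_*)$. The third is the difference of $\hat v$ and the pulled back tangential trace, in $H^{1/2}$. The curvature and the traces lie in $L_4$, so this operator and the form $B$ depend smoothly on $h$.

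The operator is onto. Indeed, $1$ and $H$ are linearly independent, so we can choose a normal part $w$ with prescribed $\int w$ and $\int Hw$. We then solve the surface divergence equation by a gradient field, extend to $\Omega$, and apply Bogovskii's theorem on both sides. Hence the kernels depend smoothly on $h$. By Korn's inequalities, $B$ is coercive on them.

Let $\mathcal N_h:\mathcal K_{\Gamma_h}\to H^{1/2}(\Gamma_*)$ map $u$ to the induced velocity of the height function. By the same construction, its range is closed and has codimension two. Put $\mathcal M(h)=\mathcal N_hB^{-1}\mathcal N_h^*$. Then \eqref{weak} reads
\begin{equation}\label{abstract}
\pa_th+\mathcal M(h)\mathcal A(h)h=-\mathcal M(h)\mathcal E(h),
\end{equation}
where $\mathcal M(h)\in\mathcal L(H^{-1/2},H^{1/2})$ is symmetric, non-negative and smooth in $h$. In particular, $\Ray$ is a continuous function of $h\in H^{7/2}$.

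\emph{Existence.} Adding a symmetric operator of finite rank turns $\mathcal M(h)$ into a coercive operator $\widetilde{\mathcal M}$. The operator $\widetilde{\mathcal M}(\mathcal A(h)+1)$ has domain $E_1$. It is self-adjoint and positive in $E_0$ for the scalar product $\langle\widetilde{\mathcal M}^{-1}\cdot,\cdot\rangle$. It differs from $\mathcal M(h)\mathcal A(h)$ by a compact map $E_1\to E_0$. So $-\mathcal M(h)\mathcal A(h)$ generates an analytic semigroup on the Hilbert space $E_0$, and it has maximal $L_5$-regularity \cite{deSimon}.

We can thus apply the theorem of Cl\'ement and Li \cite{CL}; see also \cite[Chapter 5]{PS}. It states that a quasilinear equation with these properties has a unique local solution in $H^1_5(I,E_0)\cap L_5(I,E_1)\subset C(\bar I,E_*)$, and that the time of existence is uniform for data near a given point of $E_*$. Uniqueness implies that axisymmetry is preserved. Under the assumptions of the last assertion, the height functions over a suitable $\Gamma_*$ converge in $E_*$. So the solution continues.

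\emph{Smoothness.} We use the parameter trick of Angenent \cite{Angenent}; cf.\ \cite{PS}. For $(\tau,b)$ near $(1,0)\in\R\times\R^3$, consider the surfaces $\Gamma_{\tau t}+tb$. Their height function $h_{\tau,b}$ solves a variant of \eqref{abstract}. In it the mobility is multiplied by $\tau$ and refers to the container $\Omega+tb$, and a first order drift term, linear in $b$, is added.

This equation is smooth in $(h,\tau,b)$. By the implicit function theorem in the maximal regularity class, $h_{\tau,b}(t,X)$ is smooth in $(\tau,b)$ for fixed $t>0$ and $X\in\Gamma_*$. Let $\nu_*$ be the normal of $\Gamma_*$, and let $b$ range over $T_X\Gamma_*$. The points $(\tau t,\,X+h_{\tau,b}(t,X)\nu_*(X)-tb)$ then form a smooth regular parametrization of the space-time track of the solution.
\end{proof}

\section{Nearly spherical buds}\label{app:buds}
The following bifurcation is classical \cite{OH,NT}. We include the argument because we need stability in the sense of Definition \ref{bud}.

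\begin{lemma}
For every $C_0$, there are stable buds arbitrarily $C^4$-close to any round sphere.
\end{lemma}
\begin{proof}
By scaling, we may assume that the radius is $1$. For each $\lambda_1$, choose $\lambda_2$ so that the unit sphere is critical. On spherical harmonics of degree $l$, the second variation has the eigenvalue
\[(l-1)(l+2)\big(\kappa\,l(l+1)+\lambda_1+\kappa C_0^2/2-2\kappa C_0\big).\]
Consider the value of $\lambda_1$ at which the last factor vanishes for $l=2$. Among even axisymmetric functions the kernel is then spanned by the Legendre polynomial $P_2$, and the eigenvalue crosses zero transversally. The Crandall--Rabinowitz theorem \cite{CR} gives smooth critical surfaces with height function $\tau P_2+O(\tau^2)$ and mean curvature $H=2+4\tau P_2+O(\tau^2)$.

As $\tau\to0$, the space of axisymmetric $w$ orthogonal to $1$, $H$ and $\nu_z$ converges to the orthogonal complement of $1$, $P_1$ and $P_2$. On this complement the limiting form has the eigenvalues $\kappa(l-1)(l+2)(l(l+1)-6)$ with $l\ge3$, so it is coercive in $H^2$. By translation invariance, $\nu_z$ lies in the kernel of $\mathcal Q$. Hence the surfaces are stable buds for small $\tau\ne0$.
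\end{proof}

\begin{thebibliography}{99}
\bibitem{ADM} G.~Acosta, R.~G.~Dur\'an, M.~A.~Muschietti, \emph{Solutions of the divergence operator on John domains}, Adv. Math. 206 (2006), 373--401.
\bibitem{Angenent} S.~B.~Angenent, \emph{Nonlinear analytic semiflows}, Proc. Roy. Soc. Edinburgh Sect. A 115 (1990), 91--107.
\bibitem{AD} M.~Arroyo, A.~DeSimone, \emph{Relaxation dynamics of fluid membranes}, Phys. Rev. E 79 (2009), 031915.
\bibitem{Blatt} S.~Blatt, \emph{A singular example for the Willmore flow}, Analysis 29 (2009), 407--430.
\bibitem{CL} Ph.~Cl\'ement, S.~Li, \emph{Abstract parabolic quasilinear equations and application to a groundwater flow problem}, Adv. Math. Sci. Appl. 3 (1993/94), 17--32.
\bibitem{CR} M.~G.~Crandall, P.~H.~Rabinowitz, \emph{Bifurcation from simple eigenvalues}, J. Funct. Anal. 8 (1971), 321--340.
\bibitem{deSimon} L.~de Simon, \emph{Un'applicazione della teoria degli integrali singolari allo studio delle equazioni differenziali lineari astratte del primo ordine}, Rend. Sem. Mat. Univ. Padova 34 (1964), 205--223.
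\bibitem{DRS} L.~Diening, M.~R\r{u}\v{z}i\v{c}ka, K.~Schumacher, \emph{A decomposition technique for John domains}, Ann. Acad. Sci. Fenn. Math. 35 (2010), 87--114.
\bibitem{Fourcade} B.~Fourcade, L.~Miao, M.~Rao, M.~Wortis, R.~K.~P.~Zia, \emph{Scaling analysis of narrow necks in curvature models of fluid lipid-bilayer vesicles}, Phys. Rev. E 49 (1994), 5276--5286.
\bibitem{GH} C.~Grandmont, M.~Hillairet, \emph{Existence of global strong solutions to a beam--fluid interaction system}, Arch. Ration. Mech. Anal. 220 (2016), 1283--1333.
\bibitem{HT} M.~Hillairet, T.~Takahashi, \emph{Collisions in three-dimensional fluid structure interaction problems}, SIAM J. Math. Anal. 40 (2009), 2451--2477.
\bibitem{KL} M.~K\"ohne, D.~Lengeler, \emph{Local well-posedness for relaxational fluid vesicle dynamics}, arXiv:1512.02941.
\bibitem{L1} D.~Lengeler, \emph{On a Stokes-type system arising in fluid vesicle dynamics}, arXiv:1506.08991.
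\bibitem{L2} D.~Lengeler, \emph{Asymptotic stability of local Helfrich minimizers}, arXiv:1510.01521.
\bibitem{MW} J.~McCoy, G.~Wheeler, \emph{Finite time singularities for the locally constrained Willmore flow of surfaces}, arXiv:1201.4541.
\bibitem{Metsch} J.-H.~Metsch, \emph{Axially symmetric Willmore minimizers with prescribed isoperimetric ratio}, arXiv:2303.15775.
\bibitem{NT} T.~Nagasawa, I.~Takagi, \emph{Bifurcating critical points of bending energy under constraints related to the shape of red blood cells}, Calc. Var. Partial Differential Equations 16 (2003), 63--111.
\bibitem{OR} F.~Otto, M.~G.~Reznikoff, \emph{Slow motion of gradient flows}, J. Differential Equations 237 (2007), 372--420.
\bibitem{OH} Z.-C.~Ou-Yang, W.~Helfrich, \emph{Bending energy of vesicle membranes}, Phys. Rev. A 39 (1989), 5280--5288.
\bibitem{PS} J.~Pr\"uss, G.~Simonett, \emph{Moving Interfaces and Quasilinear Parabolic Evolution Equations}, Birkh\"auser, 2016.
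\bibitem{Rupp} F.~Rupp, \emph{The Willmore flow with prescribed isoperimetric ratio}, arXiv:2106.02579.
\bibitem{Schlierf} M.~Schlierf, \emph{Introducing spontaneous curvature to the Helfrich flow: singularities and convergence}, arXiv:2404.12820.
\bibitem{SBL} U.~Seifert, K.~Berndl, R.~Lipowsky, \emph{Shape transformations of vesicles: phase diagram for spontaneous-curvature and bilayer-coupling models}, Phys. Rev. A 44 (1991), 1182--1202.
\bibitem{Sens} P.~Sens, \emph{Dynamics of non-equilibrium membrane bud formation}, arXiv:cond-mat/0304188.
\bibitem{Wheeler} G.~Wheeler, \emph{Pinchoff by surface diffusion}, arXiv:2608.21882.
\bibitem{YDT} P.~Yang, Q.~Du, Z.~C.~Tu, \emph{General neck condition for the limit shape of budding vesicles}, Phys. Rev. E 95 (2017), 042403.
\end{thebibliography}
\end{document}
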